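# Twists of supersingular elliptic curves and the relative Brauer groups Br(F(C)/F) in characteristic p

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $F$ be a field finitely generated over a perfect field of characteristic $p>0$. We prove that every finite $p$-subgroup of $\mathrm{Br}(F)$ is equal to the relative Brauer group $\mathrm{Br}(F(C)/F)$ of a genus one curve $C$. Over an arbitrary field of characteristic $p$, we prove that any finite set of $p$-algebras is split by a single genus one curve. Both statements are false for classes of order prime to $p$. The curves are twists of supersingular elliptic curves, which can be taken of the form $Y^2=X^3+c$ when $p\equiv 5 \pmod 6$. The method is to prescribe finitely many cup products in flat cohomology over a field $K$ with $[K:K^p]=p$, and then to specialize.

## §1. Introduction

Let $F$ be a field and let $C$ be a genus one curve over $F$, always assumed smooth, projective and geometrically connected. Its relative Brauer group $\mathrm{Br}(F(C)/F)$ consists of the classes in $\mathrm{Br}(F)$ split by the function field of $C$. Lichtenbaum [L] related this group to the rational points of the Jacobian of $C$, and Ciperiani and Krashen [CK] expressed its elements as cup products. Haile, Han and Wadsworth [HHW] used their formula to compute the group for the curves $Z^3=f(X,Y)$, which are twists of $Y^2=X^3+c$. This paper treats the inverse problem: which subgroups of $\mathrm{Br}(F)$ are relative Brauer groups of genus one curves?

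Clark and Saltman asked the much weaker question of whether each single class lies in some such group. The main known results are these.

- The answer is yes for index at most $5$, by work of Swets and of de Jong and Ho [dJH].
- Antieau and Auel [AA, Th. C] split the cyclic classes of degree $n$ when some elliptic curve over $F$ has full level $n$ structure. With Albert's theorem on $p$-algebras, this covers one $p$-primary class at a time when $F\supseteq\overline{\mathbb F}_p$.
- Antieau, Auel and Scavia [AAS] answered the question positively over number fields.
- The answer is no in general. Reichstein and Scavia [RS] showed that no genus one curve splits $(t_1,t_2)_\ell+\dots+(t_{2r-1},t_{2r})_\ell$ over $k((t_1))\cdots((t_{2r}))$. Here $\ell$ is a prime, $k$ contains a primitive $\ell$-th root of unity, and $r\ge7$.

We solve the inverse problem for the $p$-primary part of the Brauer group of a function field of characteristic $p$, in every dimension.

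**Theorem A.** *Let $F$ be finitely generated over a perfect field of characteristic $p>0$, and let $B$ be a finite $p$-subgroup of $\mathrm{Br}(F)$. Then there is a genus one curve $C$ over $F$ with*
$$\mathrm{Br}(F(C)/F)=B.$$
*If $B\neq0$, then for every sufficiently large power $n$ of $p$ there is such a curve with period and index both equal to $n$.*

**Theorem B.** *Let $F$ be any field of characteristic $p>0$. For every finite set of classes of $p$-power order in $\mathrm{Br}(F)$, there is one genus one curve over $F$ that splits all of them.*

The restriction to $p$-primary classes is necessary. The class of Reichstein and Scavia is defined over $k(t_1,\dots,t_{2r})$, and $k$ may be finite. We prove nothing about classes of order prime to $p$, or about characteristic $0$. Over a number field, the analogue of Theorem B for even one prime would force the ranks of elliptic curves to be unbounded. Our proof does use the unboundedness of ranks over $\mathbb F_p(t)$, which is due to Tate and Shafarevich [TS], and to Elkies [E] for $p=2$.

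The paper is organized as follows. In §2 we show that, when $[K:K^p]=p$, cup products for certain infinitesimal group schemes can be prescribed on any finite subgroup. In §3 we use this to classify the $p$-primary relative Brauer groups of the twists of a supersingular curve $E$ over such a field, provided $E(K)/pE(K)$ is finite. In §4 we construct the Jacobians we need. In §5 we pass to general fields by specialization and prove Theorems A and B. Examples are in §6.

We first set up the tool used to compute relative Brauer groups. All cohomology is fppf cohomology. Let $E$ be an elliptic curve over a field $K$, with origin $O$, and let $\delta_n\colon E(K)\to H^1(K,E[n])$ be the connecting map. For $m\mid n$, let $\iota\colon E[m]\to E[n]$ be the inclusion and let $\pi_m\colon E[n]\to E[m]$ be multiplication by $n/m$. The Weil pairing identifies $E[n]$ with its Cartier dual and gives a cup product on $H^1(K,E[n])$ with values in $\mathrm{Br}(K)$. For $\eta\in H^1(K,E[m])$ and $\xi\in H^1(K,E[n])$ we have (see [M, §23] for the last formula)
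$$\pi_m\delta_n=\delta_m,\qquad \iota\pi_m\xi=\tfrac nm\,\xi,\qquad \iota\eta\cup\xi=\eta\cup\pi_m\xi. \tag{1.1}$$

For a torsor $C$ under $E$ there is an exact sequence
$$0\to\mathrm{Pic}(C)\to\mathbf{Pic}_C(K)\xrightarrow{\ \partial\ }\mathrm{Br}(K(C)/K)\to0. \tag{1.2}$$
Translation by $E[n]$ fixes the class of the divisor $nO$. Twisting by $\xi\in H^1(K,E[n])$ therefore gives a torsor $C_\xi$ and a class $D_\xi\in\mathbf{Pic}^n_{C_\xi}(K)$. Put
$$q(\xi)=\partial(D_\xi).$$
This is the obstruction map of O'Neil [O]; see [CL] for its use in flat cohomology. The following properties are known (cf. [Z], [CS], [CK]). We indicate the proofs because $n$ will be a power of the characteristic.

**Proposition 1.1.** *With the sign of the Weil pairing suitably chosen, the following hold for $\xi,\xi'\in H^1(K,E[n])$ and $\eta\in H^1(K,E[m])$.*

(i) $q(\xi+\xi')=q(\xi)+q(\xi')+\xi\cup\xi'$.

(ii) $q(\iota\eta)=\frac nm q(\eta)$ *and* $q(\pi_m\xi)=\frac nm q(\xi)$. *In particular, $nq(\xi)=0$.*

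(iii) *The classes $q(\xi)$ and $\xi\cup\delta_nP$, for $P\in E(K)$, lie in $\mathrm{Br}(K(C_\xi)/K)$. They generate this group if $C_\xi$ has period $n$.*

*Proof.* (i) The theta group of $\mathcal O(nO)$ is a central extension of $E[n]$ by $\mathbb G_m$ whose commutator is the Weil pairing. Lifts of $\xi$ to the theta group correspond to line bundles on $C_\xi$ in the class $D_\xi$. Thus, up to sign, $q$ is the connecting map of this extension. The formula is then Zarhin's [Z], proved for flat cohomology in [PR, Prop. 2.9].

(ii) The pair attached to $\iota\eta$ is $(C_\eta,\frac nmD_\eta)$. Multiplication by $c=n/m$ twists to a morphism $C_\xi\to C_{\pi_m\xi}$. This morphism pulls $D_{\pi_m\xi}$ back to $cD_\xi$, because $[c]^*(mO)\sim c^2mO$. Now apply $\partial$. The last assertion is the case $m=1$.

(iii) Write $C=C_\xi$. The lifts of $[C]\in H^1(K,E)$ to $H^1(K,E[n])$ are the classes $\xi+\delta_nP$. Every $D\in\mathbf{Pic}^n_C(K)$ arises from such a lift, namely the $E[n]$-torsor $\{x\in C: n[x]=D\}$. Also $q(\delta_nP)=0$, since the corresponding curve has a rational point. By (i),
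$$\partial\big(\mathbf{Pic}^n_C(K)\big)=\{\,q(\xi)+\xi\cup\delta_nP : P\in E(K)\,\}.$$
If $C$ has period $n$, then $\mathbf{Pic}^n_C(K)$ generates $\mathbf{Pic}_C(K)$, and (1.2) applies. ∎

## §2. Prescribing cup products

From now on all fields have characteristic $p$. Call a finite commutative group scheme over $K$ an *$\alpha$-group* if it has a filtration whose quotients are isomorphic to $\alpha_p$. The Cartier dual $G^\vee$ of an $\alpha$-group $G$ is again an $\alpha$-group. If $E$ is supersingular, then $E[p^j]$ is an $\alpha$-group, filtered by the kernels of the iterates of Frobenius.

**Lemma 2.1.** (i) *The functor $H^1(K,-)$ takes short exact sequences of $\alpha$-groups to short exact sequences.*

(ii) *Let $L\supseteq K$ satisfy $K\cap L^p=K^p$. Then $H^1(K,G)\to H^1(L,G)$ is injective for every $\alpha$-group $G$. Consequently $E(K)\cap pE(L)=pE(K)$ for every supersingular $E$ over $K$.*

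*Proof.* The sequence $0\to\alpha_p\to\mathbb G_a\to\mathbb G_a\to0$ gives $H^1(K,\alpha_p)=K/K^p$ and $H^0(K,\alpha_p)=H^2(K,\alpha_p)=0$. So $H^0$ and $H^2$ vanish on all $\alpha$-groups, which proves (i). Injectivity in (ii) is the hypothesis when $G=\alpha_p$, and it follows in general from (i) by induction. For the last statement take $G=E[p]$. ∎

If $[K:K^p]=p$, the hypothesis of (ii) holds as soon as one element of $K$ is not a $p$-th power in $L$.

Let $[x,b)$ denote the class of the algebra with relations $i^p-i=x$, $j^p=b$, $jij^{-1}=i+1$. By [GS, §9.2], there is a surjective homomorphism
$$\Omega^1_K\to{}_p\mathrm{Br}(K),\qquad \omega\mapsto\langle\omega\rangle,\qquad\text{with }\ \langle x\,db/b\rangle=[x,b). \tag{2.1}$$
It kills the exact forms and the forms $(x^p-x)\,db/b$. For $a\in K$, write $(a)$ for its class in $H^1(K,\alpha_p)$. The next formula is classical (cf. [AM]).

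**Lemma 2.2.** *Under the standard self-duality of $\alpha_p$, one has $(a)\cup(b)=\pm\langle a\,db\rangle$.*

*Proof.* We may assume $b\notin K^p$. Let $K'=K(y)$ with $y^p=b$, and write $u'=du/dy$. Cartier's description of logarithmic derivatives gives an exact sequence
$$1\to\mathbb G_m\to R_{K'/K}\mathbb G_m\xrightarrow{u\mapsto u'/u}R_{K'/K}\mathbb G_a\xrightarrow{\ \Theta\ }\mathbb G_a\to0,\qquad\Theta(f)=f^p+f^{(p-1)}.$$
Let $\Delta\colon K\to\mathrm{Br}(K)$ be its iterated connecting map. We compute $\Delta$ on two lines in $R_{K'/K}\mathbb G_a$.

On the line of constants, $\Theta(s)=s^p$. The preimage of the kernel $\alpha_p$ consists of the units with $u'=su$. These are the eigenfunctions for translation on the $\alpha_p$-torsor $\mathrm{Spec}\,K'$, so they form the extension of $\alpha_p$ by $\mathbb G_m$ attached to $(b)$. Hence $\Delta(a)=\pm(a)\cup(b)$.

On the line spanned by $1/y$, we have $\Theta(c/y)=(c^p-c)/b$. The preimage of the kernel $\mathbb Z/p$ is generated by $\mathbb G_m$ and $y$. Hence $\Delta(a)=\pm[ab,b)=\pm\langle a\,db\rangle$. ∎

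**Proposition 2.3.** *Suppose $[K:K^p]=p$. Let $G$ be an $\alpha$-group over $K$, and let $H$ be a finite subgroup of $H^1(K,G^\vee)$. Then the map*
$$H^1(K,G)\to\mathrm{Hom}(H,\mathrm{Br}(K)),\qquad x\mapsto(h\mapsto x\cup h),$$
*is surjective.*

*Proof.* First let $G=\alpha_p$, and fix $t\in K\setminus K^p$. Every differential can be written uniquely as $\omega=\sum_{i=0}^{p-1}x_i^pt^i\,dt/t$. The Cartier operator is given by $\kappa(\omega)=x_0\,dt/t$. The terms of $\omega$ with $i\ne0$ are exact, so
$$\kappa(x^p\omega)=x\,\kappa(\omega)\qquad\text{and}\qquad\langle\kappa(\omega)\rangle=\langle\omega\rangle. \tag{2.2}$$

Let $(b_1),\dots,(b_r)$ be a basis of $H$, and write $db_i=a_i\,dt$. Since $d$ has kernel $K^p$, the $a_i$ are linearly independent over $\mathbb F_p$. Hence the Moore matrix $(a_i^{p^j})$, with $1\le i\le r$ and $0\le j<r$, is invertible.

By (2.1), any $r$ classes of order dividing $p$ can be written as $\langle\theta_1\rangle,\dots,\langle\theta_r\rangle$. Solve the linear system
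$$\sum_j a_i^{p^j}\omega_j=\theta_i\qquad(1\le i\le r)$$
in $\Omega^1_K$, and define $w\in K$ by $w\,dt=\sum_j\kappa^j(\omega_j)$. Then (2.2) gives
$$\langle w\,db_i\rangle=\sum_j\big\langle a_i\,\kappa^j(\omega_j)\big\rangle=\sum_j\big\langle\kappa^j(a_i^{p^j}\omega_j)\big\rangle=\langle\theta_i\rangle.$$
By Lemma 2.2, this settles the case $G=\alpha_p$.

In general, choose an exact sequence $0\to G'\to G\to G''\to0$ of $\alpha$-groups with $G'$ and $G''$ smaller than $G$. By Lemma 2.1, we may form $H''=H\cap H^1(K,G''^\vee)$, and $H/H''$ embeds in $H^1(K,G'^\vee)$.

Let $\lambda\colon H\to\mathrm{Br}(K)$ be a homomorphism. By induction, $\lambda|_{H''}$ is given by a class in $H^1(K,G'')$. Lift this class to $x\in H^1(K,G)$. Then $h\mapsto\lambda(h)-x\cup h$ factors through $H/H''$, so by induction it is given by some $x'\in H^1(K,G')$. The sum of $x$ and the image of $x'$ gives $\lambda$. ∎

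## §3. Relative Brauer groups of twists when $[K:K^p]=p$

Proposition 2.3 controls the classes $\xi\cup\delta_nP$. To obtain a prescribed relative Brauer group, we must also control the quadratic term $q(\xi)$ and the period. We do this by successive approximation.

Let $E$ be a supersingular elliptic curve over $K$, and let $\Lambda$ be a subgroup of $E(K)$. Call $\varepsilon\in H^1(K,E[p])$ a *starting class* for $\Lambda$ if
$$q(\varepsilon)=0,\qquad\varepsilon\cup\delta_p\Lambda=0,\qquad\varepsilon\notin\delta_p\Lambda. \tag{3.1}$$
The group $\Lambda$ has no $p$-torsion. So if $\Lambda/p\Lambda$ has finite dimension $r$, then $\Lambda/p^j\Lambda\cong(\mathbb Z/p^j)^r$ for all $j$. We put
$$r(E/K)=\dim_{\mathbb F_p}E(K)/pE(K).$$

**Lemma 3.1.** *If $[K:K^p]=p$ and $r(E/K)$ is finite, then there is a starting class for $E(K)$.*

*Proof.* Let $N\cong\alpha_p$ be the kernel of Frobenius on $E$. The group $H^1(K,N)\cong K/K^p$ is infinite, and it embeds in $H^1(K,E[p])$ by Lemma 2.1.

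As a subscheme of $E$, the group $N$ is the divisor $pO$, and it is stable under translation by $N$. For $x\in H^1(K,N)$ it therefore twists to a divisor on $C_x$ in the class $D_x$. Hence $q(x)=0$.

Let $H$ be the finite image of $\delta_pE(K)$ in $H^1(K,N^\vee)$, and let $H^\perp\subseteq H^1(K,N)$ be its annihilator. Every element of $H^\perp$ satisfies the first two conditions of (3.1). Since $\delta_pE(K)$ is finite, it suffices to show that $H^\perp$ is infinite.

If ${}_p\mathrm{Br}(K)$ is finite, then $H^\perp$ has finite index and we are done. Otherwise choose $h\in H^1(K,N^\vee)\setminus H$. By Proposition 2.3, applied to $H\oplus\mathbb F_ph$, cup product with $h$ maps $H^\perp$ onto the infinite group ${}_p\mathrm{Br}(K)$. ∎

**Proposition 3.2.** *Suppose $[L:L^p]=p$, and let $E$ be supersingular over $L$. Let $\Lambda\subseteq E(L)$ be a subgroup such that $\Lambda/p\Lambda$ is finite and $\Lambda\cap pE(L)=p\Lambda$. Let $\varepsilon$ be a starting class for $\Lambda$.*

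*Let $\gamma\in\mathrm{Br}(L)$ and $\lambda\in\mathrm{Hom}(\Lambda,\mathrm{Br}(L))$ be killed by $p^e$, and put $n=p^{e+1}$. Then there is $\xi\in H^1(L,E[n])$ with*
$$\pi_p\xi=\varepsilon,\qquad q(\xi)=\gamma,\qquad\xi\cup\delta_nP=\lambda(P)\ \text{ for all }P\in\Lambda.$$

*Proof.* By Lemma 2.1, there is a class $\xi$ with $\pi_p\xi=\varepsilon$. Its *errors* are
$$c=\gamma-q(\xi)\qquad\text{and}\qquad c(P)=\lambda(P)-\xi\cup\delta_nP\quad(P\in\Lambda).$$
They are killed by $p^e$. Indeed, $p^eq(\xi)=q(\varepsilon)=0$ by Proposition 1.1(ii), and $p^e\xi\cup\delta_nP=\varepsilon\cup\delta_pP=0$ by (1.1).

Suppose the errors are killed by $m=p^j$, where $1\le j\le e$. We will change $\xi$, keeping $\pi_p\xi=\varepsilon$, so that they are killed by $m/p$. Repeating this step proves the proposition.

We claim that the homomorphism
$$\Lambda/m\Lambda\oplus\mathbb Z/m\to H^1(L,E[m]),\qquad(P,a)\mapsto\delta_mP+a\,\pi_m\xi, \tag{3.2}$$
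is injective. Its source is a free $\mathbb Z/m$-module, so it is enough to test elements of the form $\frac mp(P,a)$. By (1.1), such an element maps to $\iota(\delta_pP+a\varepsilon)$, and $\iota$ is injective by Lemma 2.1. If $\delta_pP+a\varepsilon=0$, then $p\mid a$ because $\varepsilon\notin\delta_p\Lambda$. It follows that $P\in\Lambda\cap pE(L)=p\Lambda$. This proves the claim.

Apply Proposition 2.3 to the image of (3.2). We obtain $\eta\in H^1(L,E[m])$ with
$$\eta\cup\delta_mP=c(P)\quad(P\in\Lambda),\qquad\eta\cup\pi_m\xi=c.$$
Put $\xi'=\xi+\iota\eta$. Since $m\mid p^e$, we still have $\pi_p\xi'=\varepsilon$. By (1.1) and Proposition 1.1,
$$\xi'\cup\delta_nP=\lambda(P),\qquad q(\xi')=q(\xi)+c+\tfrac nm\,q(\eta)=\gamma+\tfrac nm\,q(\eta).$$
Now $mq(\eta)=0$ and $p$ divides $n/m$. So the only remaining error is killed by $m/p$. ∎

**Theorem 3.3.** *Suppose $[K:K^p]=p$, and let $E$ be a supersingular elliptic curve over $K$ with $r=r(E/K)$ finite. A $p$-subgroup $B\subseteq\mathrm{Br}(K)$ equals $\mathrm{Br}(K(C)/K)$ for some torsor $C$ under $E$ if and only if $B$ can be generated by $r+1$ elements.*

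*Proof.* By (1.2), the group $\mathrm{Br}(K(C)/K)$ is a quotient of $\mathbf{Pic}_C(K)\cong\mathbb Z\oplus E(K)$. It is killed by the degree of any closed point of $C$. So if it is a $p$-group, it can be generated by $r+1$ elements.

Conversely, suppose $B$ is generated by $r+1$ elements and is killed by $p^e$. Since $E(K)/p^eE(K)\cong(\mathbb Z/p^e)^r$, the group $B$ is generated by one class $\gamma$ together with the image of a homomorphism $\lambda\colon E(K)\to B$.

Take $\varepsilon$ from Lemma 3.1 and $\xi$ from Proposition 3.2. The class $p^e[C_\xi]$ is the image of $\varepsilon$ in $H^1(K,E)$, which is nonzero by (3.1). Thus $C_\xi$ has period $p^{e+1}$, and Proposition 1.1(iii) gives $\mathrm{Br}(K(C_\xi)/K)=B$. ∎

## §4. Supersingular curves of large rank

**Lemma 4.1.** *Let $K$ be a function field in one variable over a perfect field, and let $E$ be supersingular over $K$. Then $r(E/K)$ is finite and depends only on the $K$-isogeny class of $E$.*

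*Proof.* Over some finite separable extension $K'$, the curve $E$ becomes isomorphic to a curve $E_0$ defined over the constant field $k'$ of $K'$. Since $k'$ is perfect and multiplication by $p$ is purely inseparable, $E_0(k')$ is $p$-divisible. The quotient $E_0(K')/E_0(k')$ embeds in $\mathrm{Hom}(J,E_0)$, where $J$ is the Jacobian of $K'/k'$, so it is finitely generated. Hence $r(E/K')$ is finite. By Lemma 2.1(ii), so is $r(E/K)$.

An isogeny $E'\to E$ embeds $M'=E'(K)\otimes\mathbb Z_{(p)}$ in the torsion-free module $M=E(K)\otimes\mathbb Z_{(p)}$. The cokernel is killed by a power of $p$, so it is finite. The snake lemma then gives $|M'/pM'|=|M/pM|$. ∎

The next result goes back to [TS] and [E]. We include a proof valid over the prime field for every $p$.

**Proposition 4.2.** *There are supersingular elliptic curves over $\mathbb F_p(t)$ of arbitrarily large rank.*

*Proof.* Let $f$ be odd, and put $Q=p^f$ and $m=Q+1$. Let $Y$ be the smooth projective curve over $\mathbb F_p$ given by
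$$y^2=t^m+1\quad(p\text{ odd}),\qquad\qquad y^2+y=t^m\quad(p=2).$$
It is a quotient of a Hermitian curve. In the first case this is $u^m=t^m+1$, with $y=u^{m/2}$. In the second it is $u^Q+u=t^m$, with $y=u+u^2+u^4+\dots+u^{Q/2}$. Hermitian curves are maximal over $\mathbb F_{Q^2}$. Hence the Frobenius endomorphism $\Phi$ of the Jacobian $J$ of $Y$ satisfies $\Phi^{2f}=-Q$.

Let $\zeta\in\overline{\mathbb F}_p$ have order $m$, and let $\sigma$ be the automorphism $t\mapsto\zeta t$. It multiplies the regular differential $dt/y$ (or $dt$, if $p=2$) by $\zeta$. Let $g$ be the quotient of $X^m-1$ by the $m$-th cyclotomic polynomial. Since $g(\zeta)\ne0$, the endomorphism $g(\sigma)$ of $J$ is nonzero.

Fix a prime $\ell\ne p$. The characteristic polynomial of $\sigma$ on $T_\ell J$ has integer coefficients, so every primitive $m$-th root of unity is an eigenvalue of $\sigma$. We have $\Phi\sigma=\sigma^p\Phi$, and $p$ has order $2f$ modulo $m$. So $\Phi$ permutes the corresponding $\varphi(m)$ eigenspaces in cycles of length $2f$. Its characteristic polynomial is therefore divisible by $(X^{2f}+Q)^{\varphi(m)/2f}$. As $f$ is odd, it is divisible by $(X^2+p)^{\varphi(m)/2f}$.

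There is a supersingular curve $E_0$ over $\mathbb F_p$ whose Frobenius has characteristic polynomial $X^2+p$ [Wa, Th. 4.1]. By Tate's theorem [T], the group $\mathrm{Hom}_{\mathbb F_p}(J,E_0)$ has rank at least $\varphi(m)/f$.

Let $\tau$ be the involution of $Y$ over the $t$-line, and let $E_f$ be the quadratic twist of $E_0$ by $\mathbb F_p(Y)/\mathbb F_p(t)$. Then $E_f(\mathbb F_p(t))$ is the group of morphisms $v\colon Y\to E_0$ with $v\tau=-v$. Each $h\in\mathrm{Hom}_{\mathbb F_p}(J,E_0)$ gives such a morphism, namely $x\mapsto h([x-\tau x])$. This assignment is injective, because $\tau$ acts on $J$ as $-1$. So $E_f$ has rank at least $\varphi(p^f+1)/f$, which tends to infinity with $f$. ∎

**Proposition 4.3.** *Let $F$ be finitely generated over a perfect field $k$, and let $t\in F\setminus F^p$. Let $K$ be the algebraic closure of $k(t)$ in $F$. Then $[K:K^p]=p$, and for every $s$ there is a supersingular curve $E$ over $K$ with*
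$$s\le r(E/K)<\infty\qquad\text{and}\qquad E(F)=E(K).$$

*Proof.* Elements of $F$ algebraic over $k$ are $p$-th powers, so $t$ is transcendental over $k$. Thus $K$ is a function field in one variable over $k$, and $[K:K^p]=p$. The field $K^{1/p}=K(t^{1/p})$ is linearly disjoint from $F$ over $K$. Hence $F/K$ is regular, and $F=K(X)$ for a smooth geometrically integral $K$-variety $X$.

Let $A$ be the abelian Albanese variety of $X$, which exists over any field [Wi, App. A]. If $E$ is an elliptic curve over $K$, a point of $E(F)\setminus E(K)$ extends to a nonconstant morphism $X\to E$. Such a point therefore makes $E$ a quotient of $A$. By Poincaré reducibility, the elliptic quotients of $A$ lie in finitely many $K$-isogeny classes.

For the curves of Proposition 4.2, Lemma 2.1(ii) gives $r(E_f/K)\ge r(E_f/\mathbb F_p(t))$, and the right side tends to infinity. By Lemma 4.1, the curve $E_f$ is not a quotient of $A$ when $f$ is large. Take $E=E_f$ for $f$ large enough. ∎

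## §5. The general case

For $\chi\in H^1(F,\mathbb Z/p^e)$ and $b\in F^*$, let $(\chi,b)$ be the associated cyclic Brauer class. We use two classical theorems on $p$-algebras ([A, Ch. VII], [GS, §9.1]).

- Every class of $p$-power order is a sum of classes $(\chi,b)$.
- Every class split by $F(t^{1/p^e})$ equals $(\chi,t)$ for some $\chi\in H^1(F,\mathbb Z/p^e)$.

The proof of the next lemma is also Albert's.

**Lemma 5.1.** *Let $\beta_1,\dots,\beta_s\in\mathrm{Br}(F)$ have $p$-power order and not all be zero. Then there are $t\in F\setminus F^p$, $e\ge1$ and $\chi_i\in H^1(F,\mathbb Z/p^e)$ with $\beta_i=(\chi_i,t)$ for all $i$.*

*Proof.* The field $F$ is imperfect, hence infinite. By the two theorems above, it suffices to show that finitely many cyclic $p$-algebras have a common splitting field that is simple and purely inseparable over $F$.

Suppose such a field $F'=F(u)$ splits all of them but the last, $(\chi,b)$. Let $Z/F$ be the cyclic extension defined by $\chi$, of degree $p^a$. If $F'=F$, take $F(b^{1/p^a})$.

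Otherwise, let $g$ be the minimal polynomial of a primitive element of $Z/F$. Choose $c\in F$ with $g'(u+c)\ne0$, and put $z=b\,g(u+c)$. Then $dz/du\ne0$, so $z\notin F(u^p)$, and therefore $F(z)=F'$. Since $g(u+c)$ is a norm from $ZF'$, we have $(\chi,b)=(\chi,z)$ over $F'$. Thus $F(z^{1/p^a})$ contains $F'$ and splits $(\chi,b)$. ∎

The field $F$ may have large $p$-rank, so §3 does not apply to it directly. However, the character defined by a Witt vector does not change when its coordinates are replaced by their $p$-th roots. This lets us realize the generic classes $(\chi_i,t)$ over a field of $p$-rank one.

**Proposition 5.2.** *Let $K\subseteq F$ be fields with $[K:K^p]=p$, and let $t\in K\setminus F^p$. Let $E$ be supersingular over $K$ with $r(E/K)$ finite. Let $\chi_0,\dots,\chi_s\in H^1(F,\mathbb Z/p^e)$, and let $\rho_1,\dots,\rho_s\colon E(K)\to\mathbb Z/p^e$ be homomorphisms. Put $n=p^{e+1}$.*

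*Then there is $\xi\in H^1(F,E[n])$ such that $\pi_p\xi\notin\delta_pE(K)$ and*
$$q(\xi)=(\chi_0,t),\qquad\xi\cup\delta_nP=\sum_{i=1}^s\rho_i(P)\,(\chi_i,t)\quad\text{for all }P\in E(K). \tag{5.1}$$

*Proof.* Let $\mathbf y=(y_0,\dots,y_s)$ be a tuple of Witt vectors of length $e$ whose coordinates are independent indeterminates. Let $\psi_i\in H^1(K[\mathbf y],\mathbb Z/p^e)$ be the Artin–Schreier–Witt character of $y_i$. Taking roots coordinatewise, put
$$L=\bigcup_{h\ge0}K\big(\mathbf y^{1/p^h}\big).$$
Since $K=K^p(t)$, we have $L=L^p(t)$. Since $K$ is algebraically closed in $L$, we have $t\notin L^p$. Hence $[L:L^p]=p$ and $K\cap L^p=K^p$.

Let $\Lambda=E(K)$, and choose a starting class $\varepsilon\in H^1(K,E[p])$ by Lemma 3.1. By Lemma 2.1(ii), we have $\Lambda\cap pE(L)=p\Lambda$, and $\varepsilon$ is still a starting class for $\Lambda$ over $L$. Proposition 3.2 then gives $\widetilde\xi\in H^1(L,E[n])$ with
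$$\pi_p\widetilde\xi=\varepsilon,\qquad q(\widetilde\xi)=(\psi_0,t),\qquad\widetilde\xi\cup\delta_nP=\sum_{i=1}^s\rho_i(P)(\psi_i,t)\quad(P\in\Lambda). \tag{5.2}$$

These are finitely many identities, because $\Lambda/n\Lambda$ is finite. The groups $H^1(-,E[n])$, $H^1(-,E[p])$ and $H^2(-,\mathbb G_m)$ commute with filtered colimits of $K$-algebras. The map $q$ and the cup product are defined over every $K$-algebra and are functorial. So $\widetilde\xi$ is defined, and (5.2) holds, over a ring
$$R=K[\mathbf z][1/g],\qquad\mathbf z=\mathbf y^{1/p^h},\quad 0\ne g\in K[\mathbf z].$$

Let $\wp$ be Frobenius minus the identity on Witt vectors. Then $y_i\equiv z_i$ modulo $\wp W_e(R)$. So over $R$, the character $\psi_i$ is also the character of the Witt vector $z_i$. The coordinates of $\mathbf z$ are again independent indeterminates over $K$.

Choose $\mathbf w\in W_e(F)^{s+1}$ representing $(\chi_0,\dots,\chi_s)$. The morphism $\mathbf u\mapsto\mathbf w+\wp(\mathbf u)$ of affine spaces is surjective, and $F$ is infinite. Hence $g(\mathbf w+\wp(\mathbf u))\ne0$ for some $\mathbf u\in W_e(F)^{s+1}$. The substitution $\mathbf z\mapsto\mathbf w+\wp(\mathbf u)$ is a $K$-algebra homomorphism $R\to F$ that takes $\psi_i$ to $\chi_i$.

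Let $\xi$ be the image of $\widetilde\xi$. Then (5.2) gives (5.1), and it shows that $\pi_p\xi$ is the restriction of $\varepsilon$ to $F$. Finally, $K\cap F^p=K^p$, so Lemma 2.1(ii) gives $\pi_p\xi\notin\delta_pE(K)$. ∎

**Proof of Theorem A.** If $B=0$, any elliptic curve will do. Otherwise, by Lemma 5.1, the group $B$ is generated by classes $(\chi_1,t),\dots,(\chi_s,t)$ with $t\notin F^p$ and $\chi_i\in H^1(F,\mathbb Z/p^e)$. We may replace $e$ by any larger integer.

Choose $K$ and $E$ as in Proposition 4.3. Since $r(E/K)\ge s$, there is a surjection
$$(\rho_1,\dots,\rho_s)\colon E(K)\to(\mathbb Z/p^e)^s.$$
Apply Proposition 5.2 with $\chi_0=0$, and let $C=C_\xi$.

Because $E(F)=E(K)$, the class $\pi_p\xi$ does not lie in $\delta_pE(F)$. Its image $p^e[C]$ in $H^1(F,E)$ is therefore nonzero, and $C$ has period $n=p^{e+1}$. Since $q(\xi)=0$, the class $D_\xi$ contains a divisor, so $C$ also has index $n$.

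By Proposition 1.1(iii), the group $\mathrm{Br}(F(C)/F)$ is generated by the classes $\xi\cup\delta_nP$ with $P\in E(F)=E(K)$. By (5.1), these are exactly the elements of $B$. ∎

**Proof of Theorem B.** We may assume the classes are not all zero. Write them as $(\chi_1,t),\dots,(\chi_s,t)$ by Lemma 5.1. Since $t\notin F^p$, it is transcendental over $\mathbb F_p$. Take $K=\mathbb F_p(t)$, and use Proposition 4.2 to choose a supersingular $E$ with $r(E/K)\ge s$. Choose the $\rho_i$ as above and apply Proposition 5.2 with $\chi_0=0$. Each of the given classes has the form $\xi\cup\delta_nP$, so it is split by $F(C_\xi)$ by Proposition 1.1(iii). ∎

## §6. Examples, and an Azumaya algebra on the Jacobian

**Example 6.1.** Let $F$ be a global field of characteristic $p$, let $S$ be a nonempty finite set of places, and let $a\ge1$. By Theorem A, there is a genus one curve $C$ such that $F(C)$ splits a central simple $F$-algebra if and only if that algebra has exponent dividing $p^a$ and is unramified outside $S$. For this curve,
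$$\mathrm{Br}(F(C)/F)\cong(\mathbb Z/p^a)^{|S|-1}.$$
Passing to subgroups, every finite abelian $p$-group is the relative Brauer group of a genus one curve over this one field $F$.

**Example 6.2.** Let $F=\mathbb F_p(x_1,y_1,\dots,x_r,y_r)$. There is a genus one curve whose relative Brauer group is generated by $[x_1,y_1),\dots,[x_r,y_r)$. In particular, it splits the sum of these classes, which has exponent $p$ and index $p^r$. This sum is the characteristic $p$ counterpart of the class in [RS] that no genus one curve splits.

**Example 6.3.** Let $p\equiv5\pmod 6$. The curve $Y^2=X^3+1$ has $p+1$ points over $\mathbb F_p$, so it can serve as $E_0$ in Proposition 4.2. The curves in Theorems A and B can then be chosen to be twists of
$$Y^2=X^3+c,\qquad c=(t^{p^f+1}+1)^3.$$
Moreover, let $K$ be any global field of characteristic $p$ and let $c\in K^*$ be arbitrary. Theorem 3.3 lists the $p$-groups that occur as relative Brauer groups of torsors under $Y^2=X^3+c$. They are the $p$-subgroups of $\mathrm{Br}(K)$ generated by $r+1$ elements, where $r$ is the Mordell–Weil rank.

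**Remark 6.4.** The Clifford algebra of a binary cubic form $f$ defines an Azumaya algebra on the Jacobian of $Z^3=f(X,Y)$. Its fibers at rational points make up the relative Brauer group of that curve ([H], [HHW, §7]). Every group $B$ in Theorem A has a description of the same kind.

Indeed, let $C$ and $E$ be as in the proof of Theorem A. Let $\mathcal A$ be an Azumaya algebra on $E_F$ with class $(0,[C])$ in $\mathrm{Br}(E_F)\cong\mathrm{Br}(F)\oplus H^1(F,E)$. By [L], the fiber of $\mathcal A$ at $P\in E(F)=\mathbf{Pic}^0_C(F)$ has class $\pm\partial(P)$. We have $\mathbf{Pic}_C(F)=\mathbb ZD_\xi\oplus E(F)$ and $\partial(D_\xi)=0$. So the classes of the fibers of $\mathcal A$ at the rational points of $E$ are exactly the elements of $B$.
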